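\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem*{theorem}{Main Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Number of singular points]{Number of singular points of an irreducible curve in $\CC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{primary: 14H50, secondary: 14R10, 14E30, 14B05}
\keywords{affine plane curve, singular point, Betti number, orbifold Euler number}

\begin{abstract}
We prove that an irreducible algebraic curve in $\CC^2$ with first Betti number $b\ge2$ has at most $b+\sqrt{7b/2}$ singular points. This is optimal up to the constant $7/2$, which cannot be replaced by any number smaller than $2$.
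\end{abstract}

\maketitle

\section{Introduction}

The topology of an irreducible curve $C\subset\CC^2$ puts strong limits on its singularities. Let $b$ be the first Betti number of $C$ and let $s$ be the number of all its singular points, unibranched or not. If $b=0$ then $C$ is equivalent to a line or to a curve $x^p=y^q$, by the theorems of Abhyankar--Moh--Suzuki [AM, Suz] and Lin--Zaidenberg [LZ1], so $s\le1$. The Lin--Zaidenberg conjecture [LZ2], in the form given in [BZ], asserts that always $s\le 2b+1$.

Borodzik and \.Zo\l\k{a}dek [BZ] proved that $s\le3$ when $C$ is homeomorphic to $\CC^*$. Borodzik [Bor] treated curves with one place at infinity and obtained for them a bound asymptotic to $\frac{17}{11}b$. For arbitrary curves Orevkov [Or], extending an argument of Tono [To], gave a bound which is linear in $b$ but weaker than the conjectured one.

We show that the true coefficient of $b$ is $1$, and we find the order of the next term.

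\begin{theorem}
Let $C\subset\CC^2$ be an irreducible algebraic curve with first Betti number $b$ and with $s$ singular points, of which $\nu$ are ordinary nodes.
\begin{itemize}
\item[(a)] We have $s\le1$ for $b=0$, $s\le 3$ for $b=1$, and
\[
s\le b+\sqrt{7b/2}\qquad\text{for } b\ge2 .
\]
\item[(b)] We have $s\le b+\max(10,\,2\sqrt{\nu}-1)$.
\item[(c)] Let $S(b)$ be the largest value of $s$ for a given $b$. Then
\[
S(b)\ge b+\sqrt{2b}-O(b^{1/4})\qquad\text{as } b\to\infty,
\]
and $S(b)\ge b+m$ if $b=\binom m2$, $m\ge 1$. For $b=0,1,2,3,6,10,15$ we have $S(b)=1,3,4,6,10,15,21$ respectively.
\end{itemize}
\end{theorem}

Thus $S(b)-b$ has the exact order $\sqrt b$. Part (a) implies the inequality $s\le2b+1$ and shows that equality is possible only for $b\le1$. Irreducibility cannot be dropped: the union of $m$ horizontal and $m$ vertical lines has $s=b+2\sqrt b+1$.

The proof plays two estimates against each other. If some coordinate of $\CC^2$ has small degree on $C$, we intersect $C$ with its translates and integrate with respect to the Euler characteristic, in the spirit of Viro [Vi]. Otherwise the log canonical divisor stays pseudoeffective when $C$ is given a weight of order $1/(s-b)$, and we apply Langer's form [La] of the Bogomolov--Miyaoka--Yau (BMY) inequality. The idea of varying the weight of a curve in this inequality comes from Langer [La] and Miyaoka [Mi]. Minimal models with the weight $\frac12$ were used to count cusps by Palka [Pa] and Koras--Palka [KP].

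We have not determined the constant in front of $\sqrt b$, which lies between $\sqrt2$ and $\sqrt{7/2}$. We expect that $b\ge\binom{s-b}{2}$ whenever $s>b$, which would make $\sqrt2$ the right value. We prove this inequality only when $s-b\le3$ (Section 3.1) and when some coordinate has degree at most $s-b+2$ on $C$ (Proposition 2.3).

\section{Invariants of singular points and of curves}

We write $e(\cdot)$ for the topological Euler characteristic and put $t_+=\max(t,0)$. A \emph{boundary} is a $\QQ$-divisor with coefficients in $[0,1]$. For log canonical (lc), dlt and plt pairs see [KM].

\subsection{Local invariants}

Langer [La, Definition 3.1] attaches to a point $z$ of a normal surface $Y$ with a boundary $\Delta$ an analytic invariant $\eorb(z;Y,\Delta)$, the \emph{local orbifold Euler number}. We need only the following properties.

\begin{proposition}[Langer]
Let $(Y,\Delta)$ be lc at $z$.
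\begin{itemize}
\item[(a)] If $\sigma\colon(Y',z')\to(Y,z)$ is a finite map of normal germs and $K_{Y'}+\Delta'=\sigma^*(K_Y+\Delta)$ for a boundary $\Delta'$, then
$\eorb(z';Y',\Delta')=\deg\sigma\cdot\eorb(z;Y,\Delta)$.
\item[(b)] If $Y$ is smooth at $z$ then $\mult_z\Delta\le2$ and $\eorb(z;Y,\Delta)\le(1-\frac12\mult_z\Delta)^2$.
\item[(c)] If $A=\{y^2=x^l\}$, $l\ge2$ and $0\le\alpha\le\frac12$, then
\[
\eorb(0;\CC^2,\alpha A)=1-2\alpha+\tfrac1{2l}\bigl(1-l(\tfrac12-\alpha)\bigr)_+^2 .
\]
\end{itemize}
\end{proposition}

Part (a) is the local form of [La, Corollary 3.7]; see also [Li, Section 2.2]. Part (b) is [La, (0.2.3)]. Part (c) is a case of [La, Theorem 9.4.2], tabulated in [DP, Appendix A].

We put
\[
\psi(\alpha)=\tfrac1{24}(6\alpha-1)_+^2 .
\]
Note that $\psi(\alpha)=0$ for $\alpha\le\frac16$ and that $\psi(\alpha)\le\alpha^2$ for $0\le\alpha\le\frac12$.

\begin{lemma}
\textup{(a)} Let $z$ be a smooth point or a quotient singularity of $Y$. If $(Y,\Delta)$ is lc and $z$ lies on a component of $\Delta$ with coefficient $1$, then $\eorb(z;Y,\Delta)\le0$.

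\textup{(b)} Let $z$ be a singular point of a reduced curve $A\subset\CC^2$. Let $0\le\alpha\le\frac12$ and let $(\CC^2,\alpha A)$ be lc at $z$. Then $\eorb(z;\CC^2,\alpha A)$ is at most $1-2\alpha+\alpha^2$ if $z$ is a node, and at most $1-2\alpha+\psi(\alpha)$ otherwise.
\end{lemma}

\begin{proof}
(a) By Proposition 2.1 (a) we may assume that $Y$ is smooth. If the given component is singular at $z$, we use Proposition 2.1 (b). Otherwise it is $\{x=0\}$ in local coordinates. Under the map $(x,y)\mapsto(x^j,y)$ the pair pulls back to an lc pair with a boundary. Proposition 2.1 (a), (b) gives $j\cdot\eorb(z;Y,\Delta)\le1$ for every $j\ge1$.

(b) For double points we use Proposition 2.1 (c). Its last term is nonincreasing in $l$, and it equals $\alpha^2$ for $l=2$ and $\psi(\alpha)$ for $l=3$. At a point of multiplicity at least $3$, Proposition 2.1 (b) gives the bound $(1-\frac32\alpha)^2$. For $\alpha\le\frac49$ this is at most $1-2\alpha$. For $\frac49\le\alpha\le\frac12$ it is at most $\frac19$, whereas $1-2\alpha+\psi(\alpha)=\frac1{24}(5-6\alpha)^2\ge\frac16$.
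\end{proof}

Now let $Y$ be projective, let $\Delta=\sum a_i\Delta_i$, and let $\Sigma$ be the set of singular points of $Y$ and of $\bigcup\Delta_i$. The global orbifold Euler number [La, Definition 3.4] is
\[
\eorb(Y,\Delta)=e\Bigl(Y\setminus\bigl(\Sigma\cup\textstyle\bigcup\Delta_i\bigr)\Bigr)+\displaystyle\sum_i(1-a_i)\,e(\Delta_i\setminus\Sigma)+\sum_{z\in\Sigma}\eorb(z;Y,\Delta).
\]

\begin{proposition}[{[La, Theorem 0.1]}]
If $(Y,\Delta)$ is lc and a multiple of $K_Y+\Delta$ is effective, then $(K_Y+\Delta)^2\le3\,\eorb(Y,\Delta)$.
\end{proposition}

\subsection{Invariants of an affine curve}

Let $C=\{f=0\}$ be as in the Main Theorem. We call
\[
k=s-b
\]
the \emph{surplus} of $C$. In the rest of Section 2 we assume that $k\ge1$, so that $C$ is singular. We have $e(C)=1-b$. Every node contributes a loop, so $\nu\le b$.

A \emph{coordinate} is a polynomial $x$ such that $(x,y)$ is an automorphism of $\CC^2$ for some $y$. Since $C$ is singular, no coordinate is constant on it. The \emph{width} $n$ of $C$ is the least degree of the map $x\colon C\to\CC$, taken over all coordinates $x$.

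\begin{proposition}
\textup{(a)} For every coordinate $x$, the line $\{x=0\}$ meets $C$ in $\CC^2$ with total multiplicity at least $k+1$. Moreover $n\ge k+1$.

\textup{(b)} We have
\begin{equation}\label{eq:transl}
b\ge\binom k2-\binom{n-k-1}{2}.
\end{equation}
\end{proposition}

\begin{proof}
All integrals below are taken with respect to the Euler characteristic. They satisfy Fubini's theorem for constructible functions [Vi]. Let $w(z)=\min(\mult_zC,2)$ for $z\in\CC^2$. Then
\[
\int w=e(C)+s=k+1,\qquad \int w^2=k+1+2s .
\]
Fix coordinates $(x,y)$, let $n_x=\deg_yf$ be the degree of $x$ on $C$, and put $M(a)=\sum_yw(a,y)$. The intersection number of $C$ with $\{x=a\}$ lies between $M(a)$ and $n_x$. So $M=n_x-\varepsilon$, where $\varepsilon\ge0$ is integer valued and has finite support. Put $d=\sum_a\varepsilon(a)$. Then
\[
k+1=\int M=n_x-d\le n_x-\varepsilon(0)=M(0),
\]
which proves (a).

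For (b) take $n_x=n$, so that $d=n-k-1$. Put $I(c)=\int w(x,y)\,w(x,y+c)$ for $c\in\CC$. Then
\begin{equation}\label{eq:I}
\int_\CC I=\int M^2=n^2-2nd+\sum_a\varepsilon(a)^2\ge(k+1)^2-d^2+d .
\end{equation}
Consider the scheme
\[
Z=\{f(x,y)=f(x,y+c)=0\}\subset\CC^2\times\CC^* .
\]
It is open in the fibre product of two copies of $C$ over the $x$-line. Hence it is a complete intersection curve which is quasi-finite and generically \'etale over that line, and so it is reduced. No nonzero translation preserves $C$, because $C$ is not a line. Therefore the map $c\colon Z\to\CC^*$ is quasi-finite as well. Its general fibre consists of some number $I_0$ of reduced points, and every fibre has length at most $I_0$.

For $c\ne0$ the number $I(c)$ does not exceed the length of the fibre over $c$, and equals it when the fibre is reduced. Thus $I\le I_0$ on $\CC^*$, with equality outside a finite set. As $e(\CC^*)=0$, we get $\int_{\CC^*}I\le0$, that is
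\[
\int_\CC I\le I(0)=k+1+2s .
\]
Together with \eqref{eq:I} and $s=b+k$ this gives $2b\ge k(k-1)-d(d-1)$.
\end{proof}

\subsection{Minimal models}

Let $X\to\PP^2$ be a log resolution of the union of the closure of $C$ and the line at infinity $L_\infty$, which is an isomorphism over $\CC^2\setminus\Sing C$. Let $D$ be the reduced preimage of $L_\infty\cup\Sing C$. Its components form a basis of $\operatorname{Pic}X$. We keep the letter $C$ for the strict transform of the curve on $X$, and the letters $C$, $D$ for the direct images of these divisors on other surfaces. By $C_{\rm reg}$ we always mean the smooth locus of the original affine curve, so $e(C_{\rm reg})=1-b-s$.

Call a projective surface $Y$ with quotient singularities \emph{admissible} if it is obtained from $X$ by contracting some components of $D$. The preimage of $L_\infty$ is not negative definite, so it is never contracted entirely. If the preimage of a point $z\in\Sing C$ is contracted entirely, we get back the smooth point $z$ of $\CC^2$. Hence $Y\setminus D$ is $\CC^2$ with some singular points of $C$ removed. The Picard number of $Y$ is the number of components of $D$ on $Y$.

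\begin{lemma}
Let $Y$ be admissible, let $A\not\subset D$ be an irreducible curve on $Y$, and let $A^\circ$ be the smooth locus of $A\setminus D$. Then
\[
(K_Y+D+A)\cdot A\ge-e(A^\circ).
\]
If the left-hand side is negative, then $A^\circ=\{x=0\}\subset\CC^2$ for a coordinate $x$.
\end{lemma}

\begin{proof}
By adjunction [Ko, Section 4.1] the left-hand side equals $2g-2+\sum c_z$. Here $g$ is the genus of the normalization of $A$, the sum runs over its points $z$ outside $A^\circ$, and $c_z$ is the coefficient of the different. We must check that $c_z\ge1$.

Over a smooth point of $Y$, the number $c_z$ is the conductor exponent of $A$ at $z$ plus the intersection number of the corresponding branch with $D$. One of these two integers is positive. A singular point of $Y$ lies on $D$, and there we pass to the local uniformizing cover. If $z'$ lies over $z$ with ramification index $r$, then $r(c_z-1)=c_{z'}-1\ge0$.

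If the left-hand side is negative, then the smooth affine curve $A^\circ$ has positive Euler characteristic, so $A^\circ\cong\CC$. Such a curve is closed in $\CC^2$, and the Abhyankar--Moh--Suzuki theorem says that it is the zero set of a coordinate.
\end{proof}

Fix a rational $\alpha\in(0,1]$ and run the minimal model program for the dlt pair $(X,D+\alpha C)$; see [KM, Fu]. Each step contracts a curve $A$ with $A^2<0$ and $(K+D+\alpha C)\cdot A<0$. All the pairs remain dlt, so the surfaces have quotient singularities. On the last surface $Y$ there are three possibilities: $K_Y+D+\alpha C$ is nef, and then semiample; or it is negative on the fibres of a $\PP^1$-fibration; or $Y$ has Picard number one and $-(K_Y+D+\alpha C)$ is ample. The next statement is an inequality of Noether--Fano type.

\begin{proposition}
If $\max\bigl(\frac1{k+1},\frac2n\bigr)\le\alpha\le1$, then $Y$ is admissible and $K_Y+D+\alpha C$ is nef.
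\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that an admissible surface contains no irreducible curve $A\not\subset D$ with $A^2\le0$ and $(K+D+\alpha C)\cdot A<0$.

If $A=C$, then $(K+D+C)\cdot C<0$. By Lemma 2.2 the curve $C$ is then a line, although it is singular. If $A\ne C$, then
\[
(K+D+A)\cdot A+\alpha\,C\cdot A<0 .
\]
By Lemma 2.2, $A^\circ$ is a coordinate line and the first summand is at least $-1$. So $C\cdot A<1/\alpha\le k+1$, contrary to Proposition 2.3 (a).

By induction, the program contracts only components of $D$, and it does not end with a fibration. It remains to exclude the case where $Y$ has Picard number one and $-(K_Y+D+\alpha C)$ is ample. In that case $D$ is irreducible and $Y\setminus D=\CC^2$.

\emph{Step 2.} The pair $(Y,D)$ is plt. So on the minimal resolution $\mu\colon\widetilde Y\to Y$ the complement of $\CC^2$ consists of the smooth rational curve $\widetilde D$ and of exceptional chains, each of which meets $\widetilde D$ transversally in an end component [KM, Theorem 4.15]. A minimal normal crossing completion of $\CC^2$ has a chain as its boundary [Ra, Mo]. Hence there are at most two exceptional chains. Let $p\le q$ be their determinants, an empty chain having determinant $1$.

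The boundary components form a basis of the unimodular lattice $\operatorname{Pic}\widetilde Y$, so $pq\,D^2=1$. Adjunction gives $(K_Y+D)\cdot D=-\frac1p-\frac1q$. The class group of $Y$ is $\mathbb ZD$. Therefore
\begin{equation}\label{eq:fano}
K_Y+D\sim-(p+q)D,\qquad \alpha\,C\cdot D<\frac1p+\frac1q\le\frac2p .
\end{equation}

\emph{Step 3.} We show that $h^0(Y,pD)\ge2$. If $q=1$, then $Y=\PP^2$ and this is clear. Otherwise let $T$ be the component farthest from $\widetilde D$ in the chain of determinant $q$. By unimodularity there is a divisor $F$ on $\widetilde Y$ with $F\cdot T=1$ which is orthogonal to all other boundary components.

Write $\mu^*\mu_*F=F+\Theta$, where $\Theta$ is supported on this chain. By Cramer's rule, $\Theta$ has coefficient $1/q$ at the component meeting $\widetilde D$, and some coefficient $\iota\in(0,1)$ at $T$. Hence $\mu_*F\cdot D=1/q$, that is $\mu_*F\sim pD$. It follows that $F^2=p/q-\iota>-1$, so $F^2\ge0$.

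The sum of $K_{\widetilde Y}$ and the reduced boundary has the same intersection numbers with the chain as $\Theta$. So $T$ has coefficient $1-\iota$ in $\mu^*(K_Y+D)-K_{\widetilde Y}$, and
\[
K_{\widetilde Y}\cdot F=-\frac{p+q}{q}-(1-\iota)=-2-F^2 .
\]
We have $h^2(F)=0$, because $pD-K_Y$ is ample. The Riemann--Roch theorem gives $h^0(Y,pD)\ge h^0(F)\ge F^2+2\ge2$.

\emph{Step 4.} By Step 3, some nonconstant polynomial has a pole of order at most $p$ along $D$. Let $x$ be one of its irreducible factors and let $A$ be the closure of $\{x=0\}$. Then $A\sim aD$ with $0<a\le p$. By \eqref{eq:fano} we have $(K_Y+D+A)\cdot A<0$, so $x$ is a coordinate by Lemma 2.2. Its degree on $C$ is at most $a\,C\cdot D<2/\alpha\le n$. This contradicts the definition of the width.
\end{proof}

We can now state the form of the BMY inequality that we shall use.

\begin{proposition}
Let $\tau$ and $\alpha$ be rational numbers such that $\max\bigl(\frac1{k+1},\frac2n\bigr)\le\tau\le\alpha\le\frac12$. Then
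\begin{align}
\tfrac23\,b\,(\alpha-\tau)^2&\le1-\alpha(k+1)+\nu\alpha^2+(s-\nu)\psi(\alpha)\label{eq:bmy1}\\
&\le1-\alpha(k+1)+b\alpha^2+k\psi(\alpha).\label{eq:bmy2}
\end{align}
\end{proposition}

\begin{proof}
For rational $t\in[\tau,1]$ put $L_t=K_X+D+tC$. By Proposition 2.4 we have $L_t=H_t+N_t$, where $H_t$ is the pull-back of the nef log canonical divisor of an admissible surface $Y_t$, and $N_t\ge0$ is exceptional over $Y_t$. In particular $L_t$ is pseudoeffective and $\vol(L_t)=H_t^2$.

Lemma 2.2, applied to $C$ on $Y_1$, gives $H_1\cdot C\ge-e(C_{\rm reg})=b+s-1\ge2b$. Hence
\[
H_1^2=H_1\cdot L_1=H_1\cdot L_\tau+(1-\tau)H_1\cdot C\ge2b(1-\tau).
\]
With $\theta=(\alpha-\tau)/(1-\tau)$ we have $L_\alpha=\theta L_1+(1-\theta)L_\tau$. Adding a pseudoeffective divisor does not decrease the volume, so
\begin{equation}\label{eq:vol}
H_\alpha^2\ge\theta^2H_1^2\ge2b(\alpha-\tau)^2 .
\end{equation}

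Next we estimate $\eorb(Y_\alpha,D+\alpha C)$. The complement of $D\cup C$ is $\CC^2\setminus C$, whose Euler characteristic is $b$. By Lemma 2.1 (a) the points of $D$ contribute at most $0$. The singular points of $C$ which lie in $Y_\alpha\setminus D$ are estimated in Lemma 2.1 (b). Those estimates are nonnegative, so we may sum them over all $s$ singular points. We obtain
\[
\eorb(Y_\alpha,D+\alpha C)\le b+(1-\alpha)(1-b-s)+s(1-2\alpha)+\nu\alpha^2+(s-\nu)\psi(\alpha),
\]
and this is the right-hand side of \eqref{eq:bmy1}. So \eqref{eq:bmy1} follows from \eqref{eq:vol} and Proposition 2.2. Inequality \eqref{eq:bmy2} holds because $\nu\le b$ and $\psi(\alpha)\le\alpha^2$.
\end{proof}

\subsection{Scheme of the proof of Main Theorem}

Part (a) follows from three implications:
\begin{equation}\label{eq:goal}
k\ge2\ \Rightarrow\ b\ge1,\qquad k\ge3\ \Rightarrow\ b\ge3,\qquad k\ge3\ \Rightarrow\ b\ge\tfrac27k^2 .
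\end{equation}
We distinguish two cases:
\begin{itemize}
\item[A] $2\le k\le14$,
\item[B] $k\ge15$.
\end{itemize}
Each of them has two subcases:
\begin{itemize}
\item[(1)] the width is small, and we use \eqref{eq:transl};
\item[(2)] the width is large, and we use \eqref{eq:bmy2}.
\end{itemize}
After that we prove part (b) and construct the curves needed for part (c).

\section{Proof of Main Theorem}

\subsection{Cases A1 and A2.}

If $n=k+1$, then $b\ge\binom k2$ by \eqref{eq:transl}. If $n\ge k+2$, we may take $\tau=\alpha=2/(k+2)$ in Proposition 2.5. Multiplying \eqref{eq:bmy2} by $(k+2)^2/4$ we get
\[
b\ge\beta_k:=\frac k4\Bigl(k+2-\frac{(10-k)_+^2}{24}\Bigr).
\]
The first values are
\begin{equation}\label{eq:table}
\begin{array}{c|cccccccc}
k&2&3&4&5&6&7&8&9\\ \hline
\lceil\beta_k\rceil&1&3&5&8&11&16&20&25
\end{array}
\end{equation}
and $\beta_k=k(k+2)/4$ for $k\ge10$. We always have $\beta_k\le\binom k2$, so $b\ge\lceil\beta_k\rceil$ in both subcases. For $3\le k\le9$ the entries of the table exceed $\frac27k^2$. For $10\le k\le14$ we have $k(k+2)/4\ge\frac27k^2$. This proves \eqref{eq:goal} for $k\le14$.

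\subsection{Case B1.}

Let $k\ge15$ and $n<\frac85k$. Then $0\le n-k-1<\frac35k$, so $\binom{n-k-1}2\le\frac9{25}\binom k2$. By \eqref{eq:transl},
\[
b\ge\tfrac8{25}k(k-1)>\tfrac27k^2 .
\]

\subsection{Case B2.}

Let $k\ge15$ and $n\ge\frac85k$. We take $\tau=5/(4k)$ and $\alpha=2\tau$ in Proposition 2.5. Then $\alpha\le\frac16$, so $\psi(\alpha)=0$. Since $\alpha(k+1)>\frac52$, inequality \eqref{eq:bmy2} gives
\[
\tfrac23\,b\tau^2\le-\tfrac32+4b\tau^2 .
\]
Therefore
\[
b\ge\frac9{20\tau^2}=\frac{36}{125}k^2>\frac27k^2 .
\]
This completes the proof of \eqref{eq:goal} and of part (a).

\subsection{The bound in terms of nodes.}

Let $k\ge11$. Since $n\ge k+1$, we may take $\tau=\alpha=2/(k+1)\le\frac16$. Then \eqref{eq:bmy1} reads $(k+1)^2\le4\nu$. This proves part (b).

\subsection{Curves with many singular points.}

We use plane sections of the classical discriminant. Let $G(t)$ be a monic polynomial of degree $m+2\ge3$. Let $C_G$ be the set of points $(x,y)$ for which $\Phi(t)=G(t)+xt+y$ has a multiple root. It is parametrized by this root:
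\[
x=-G'(t),\qquad y=tG'(t)-G(t).
\]
We have $dy/dx=-t$. So the parametrization is birational, and different branches through one point have different tangents. A zero of $G''$ of order $a$ gives a cusp of type $(a+1,a+2)$, with $\delta$-invariant $\binom{a+1}2$. All other branches are smooth. The projective closure of $C_G$ has degree $m+2$ and is smooth at its only point at infinity. Hence the $\delta$-invariants of the singular points of $C_G$ add up to $\binom{m+1}2$.

Call $G$ \emph{good} if no polynomial $\Phi$ has three distinct multiple roots, or two distinct multiple roots one of which is a zero of $G''$. Let $G$ be good and let $G''$ have $r$ distinct zeros, of orders $a_1,\dots,a_r$. Then the singular points of $C_G$ are $r$ cusps and $b$ nodes. As $\sum a_i=m$, we get
\begin{equation}\label{eq:ex}
b=\binom m2-\sum_{i=1}^r\binom{a_i}2,\qquad s=b+r .
\end{equation}

\emph{Triangular values of $b$.} Take $G=t^{m+2}+t^2$. Then $(m+2)\Phi-t\Phi'$ has degree $2$, so $\gcd(\Phi,\Phi')$ has degree at most $2$ and $G$ is good. The zeros of $G''$ are simple. Thus $b=\binom m2$ and $s=b+m$.

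\emph{Large values of $b$.} Let $m$ be the least positive integer with $\binom m2\ge b$. By Gauss's theorem on sums of three triangular numbers,
\[
\binom m2-b=\binom{a_1}2+\binom{a_2}2+\binom{a_3}2,\qquad a_i\ge1 .
\]
The left-hand side is less than $m$, so $a_i-1<\sqrt{2m}$. Let $V$ be the affine space of monic polynomials $G$ of degree $m+2$ such that $G''$ is divisible by $\prod_{i=1}^3(t-i)^{a_i}$. For large $b$ we have $m\ge\sum a_i+13$. By Hermite interpolation we can then prescribe freely, for $G\in V$, the $1$-jets at $1,2,3$ together with the $2$-jets at any three other points.

Given points are multiple roots of one polynomial $\Phi$ exactly when the tangents to the graph of $G$ at these points coincide. This imposes:
\begin{itemize}
\item four independent conditions on $V$ for a triple of points, which depends on at most three parameters;
\item three conditions for a pair $(t,t')$ with $t\notin\{1,2,3\}$, if we also require $G''(t)=0$, and such a pair depends on at most two parameters;
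\item two conditions for a pair with $t\in\{1,2,3\}$, which depends on at most one parameter.
\end{itemize}
Hence a general $G\in V$ is good. The remaining zeros of its second derivative are simple and different from $1,2,3$. By \eqref{eq:ex} the curve $C_G$ has first Betti number $b$, and
\[
s-b=m-\sum_{i=1}^3(a_i-1)>m-3\sqrt{2m}=\sqrt{2b}-O(b^{1/4}).
\]

\emph{The value $b=2$.} Take $x=t^3-3t$, $y=3t^5-5t^3$. Put $u=t+t'$. After division by $t-t'$, the equations $x(t)=x(t')$ and $y(t)=y(t')$ become $tt'=u^2-3$ and $(u^2-4)(u^2+1)=0$. The values $u=\pm2$ give two cusps, and the values $u=\pm i$ give two self-intersections. These four points are distinct, because $x=3u-u^3$ there. So $b=2$ and $s=4$.

Finally, \eqref{eq:table} and \eqref{eq:goal} show that for $b=0,1,2,3,6,10,15$ the surplus is at most $1,2,2,3,4,5,6$ respectively. The above curves attain these values. This proves part (c) and finishes the proof of the Main Theorem. \qed

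\end{document}
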